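# On the fibres of the commutator map

Claude

*Autonomous unpublished manuscript*

## Introduction

**0.1.** Let $G$ be a simply connected almost simple algebraic group of rank $r$ over an algebraically closed field $\mathbf k$ of characteristic $p\ge0$, and let $\mathcal Z_G$ be its centre. Define $\kappa:G\times G\to G$ by $\kappa(x,y)=xyx^{-1}y^{-1}$. This map is surjective [Re], and every irreducible component of a fibre has dimension $\ge\dim G$. The fibre over $1$ has dimension $\dim G+r$. We are concerned with the fibres over the non-central elements.

For a product of two or more commutators, the fibres have the expected dimension by [Li] (for $p=0$) and [LS]. A single commutator is a borderline case. Larsen and Lu [LL] proved that $\kappa$ is flat over $G-\mathcal Z_G$ when $G=SL_n$. Additive analogues in characteristic $0$ are studied in [CB], [GG] for type $A$, and in [Lo] for the minimal orbit of type $C$. As far as I know, flatness has remained open for the other types, and so has irreducibility of the fibres.

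We say that $g\in G$ is a *transvection* in the following two cases:

- $G=SL_{r+1}$ or $Sp_{2r}$, and $g-1$ has rank one;
- $p=2$, $G=Spin_{2r+1}$, and $g$ is a short root element.

We shall prove the following, with no restriction on $p$.

(a) *$\kappa$ is flat over $G-\mathcal Z_G$.*

(b) *If $g\notin\mathcal Z_G$ then $\kappa^{-1}(g)$ is irreducible, except when $G=SL_n$, $n\ge3$, and $g$ is a transvection. In that case it has $n-1$ irreducible components.*

(c) *If $g$ is neither central nor a transvection, then the scheme $\kappa^{-1}(g)$ is reduced. If moreover $\mathbf k$ is uncountable, the pairs which generate a dense subgroup of $G$ are dense in $\kappa^{-1}(g)$.*

Transvections must be excluded from the last assertion. Indeed, two matrices $x,y$ such that $xy-yx$ has rank one are simultaneously triangularizable [Gu].

**0.2.** Now let $\mathbf k$ be an algebraic closure of $F_q$, and let $F:G\to G$ be the Frobenius map of an $F_q$-structure. For $g\in G^F$ let $N(g)=|\kappa^{-1}(g)^F|$. Garion and Shalev [GS] showed that almost every element $h$ of a large finite simple group $S$ is a commutator in about $|S|$ ways, and is the commutator of a generating pair. Shalev [Sh] conjectured that, for groups of Lie type of bounded rank, the first assertion holds for every $h\ne1$. The character table of $SL_3(F_q)$ shows that some exception has to be made. We determine all the exceptions. The implied constants below depend only on $r$.

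(a) *If $g\in G^F$ is not central, then $N(g)=|G^F|\,(c(g)+O(q^{-1/2}))$. Here $c(g)=n-1$ for a transvection in $SL_n(F_q)$, $c(g)=0$ for a transvection in $SU_n(F_q)$ with $n$ odd, and $c(g)=1$ otherwise.*

(b) *Let $S$ run through the finite simple groups of Lie type of bounded rank. An element $h\in S-\{1\}$ is a commutator in $(1+o(1))|S|$ ways as $|S|\to\infty$, uniformly in $h$. The only exceptions are the transvections in $PSL_n(F_q)$, $n\ge3$, and in $PSU_n(F_q)$, $n$ odd. For these, $1$ must be replaced by $1+(n-2)/\gcd(n,q-1)$ and $1-1/\gcd(n,q+1)$ respectively.*

(c) *If $g\in G^F$ is neither central nor a transvection, then the proportion of pairs in $\kappa^{-1}(g)^F$ which generate $G^F$ is $1-O(q^{-1/2})$.*

Thus, for large $q$, the commutators of generating pairs of $G^F$ are exactly the non-central elements other than transvections. For $SL_2$ this was known from [MW]. We make no assertion when the rank is unbounded.

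**0.3.** As in [LS] and [LL], we use the Lang–Weil estimate and the formula of Frobenius

(a) $N(g)=|G^F|\sum_{\chi\in\mathrm{Irr}\,G^F}\chi(g)/\chi(1)$.

All but a bounded number of the $\chi$ are of the form $\pm R_M^G(\psi)$. Here $M$ is a proper Levi subgroup, which in general is not a Levi subgroup of any $F$-stable parabolic subgroup.

Lusztig [L20] showed that for large $q$ the map $R_M^G$ agrees with a map defined by intersection cohomology, in which no parabolic subgroup appears. This is the idea on which the present paper rests. It allows us to study supports by means of a parabolic subgroup which is not $F$-stable. We deduce in §1 that $R_M^G(f)(g)$ depends only on the restriction of $f$ to the closure of the class of $g$. (For good $p$ this is essentially contained in [DLM].) The resulting estimate is just strong enough to control the sum (a), thanks to an inequality proved in §2. Lusztig's functors were used earlier to bound character values in [BLST] and [TT].

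Transvections are treated in §3. In §4 we prove 0.1(a),(b) and 0.2(a),(b). In §5 we prove 0.1(c) and 0.2(c). Two variants are given in §6.

**0.4.** *Notation.* For an algebraic group $H$ and $h\in H$, let $D_H(h)$ be the conjugacy class and $Z_H(h)$ the reduced centralizer of $h$. Let $\mathcal Z_H$ be the centre of $H$ and $H_{der}$ its derived subgroup. We write $h=h_sh_u$ for the Jordan decomposition.

By a Levi subgroup we mean a Levi subgroup of a parabolic subgroup. For such a subgroup $M$ we set $d_M=\dim\mathcal Z_M$. The unipotent radical of a parabolic subgroup $P$ is denoted by $U_P$. Let $T$ be a maximal torus of $G$ and $W$ the Weyl group.

We identify $\bar{\mathbf Q}_l$ with $\mathbf C$. The space $cl(H^F)$ of class functions carries the usual inner product, and ${}^*R_M^G$ is the adjoint of $R_M^G$. The word "bounded", the symbol $O(\,)$ and the letter $C$ refer to constants depending only on $r$.

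## 1. An estimate for $R_M^G$

**1.1.** In this section $G$ may be any connected reductive group of rank $r$ over $F_q$, and $M$ is an $F$-stable Levi subgroup. We assume that $q$ exceeds a constant depending only on $r$, so that the results of [L90] and [L20] apply.

An admissible complex is the intersection cohomology complex, shifted so as to be perverse, of an admissible local system on a stratum [L20, 1.5]. By [L85, 23.1, 25.2], completed by [L12], we have:

(a) *The admissible complexes are the character sheaves. The characteristic functions $\chi_A$ of the $F$-stable ones form an orthogonal basis of the space of class functions.*

Let $A$ be the admissible complex on $M$ defined by a local system $\mathcal E$ on a stratum $Y'$. In [L20, 1.2, 1.3] one finds an open subset $Y'_r$ of $Y'$, a stratum $Y$ of $G$, and a finite covering
$$\tilde Y=\{(g,xM);\ x^{-1}gx\in Y'_r\}\to Y.$$
Let $j(\mathcal E)$ be the direct image on $Y$ of the local system on $\tilde Y$ defined by $\mathcal E$. Its intersection cohomology complex $\tilde A$ is a direct sum of character sheaves. The main result of [L20] (see 0.1(b) and 1.7 there) states:

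(b) *If $A$ is $F$-stable, then $R_M^G(\chi_A)$ is the characteristic function of $\tilde A$ with respect to an isomorphism $F^*\tilde A\to\tilde A$.*

Let $P$ be any parabolic subgroup with Levi subgroup $M$. Let $\mathrm{ind}_P$ and $\mathrm{res}_P$ be the functors of [L85]. We have

(c) $\tilde A\cong\mathrm{ind}_PA$.

Indeed, $A$ is a summand of a complex induced from a cuspidal datum on a Levi subgroup $L\subset M$. By transitivity [L85, 4.2] and by [L84, 4.5], $\mathrm{ind}_PA$ is the intersection cohomology extension of its restriction to $Y$. By [L84, 4.3(c)], the map $(g,xM)\mapsto(g,xP)$ carries $\tilde Y$ onto
$$\{(g,xP);\ g\in Y,\ x^{-1}gx\in\bar Y'U_P\}.$$
This map is injective, since an element of $P$ which normalizes $L$ lies in $M$. Hence the restriction in question is $j(\mathcal E)$, up to shift. This proves (c).

**1.2.** Let $\Sigma$ be a closed $F$-stable subset of $G$ which is a union of conjugacy classes. We show:

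(a) *If $f\in cl(G^F)$ vanishes outside $\Sigma$, then ${}^*R_M^Gf$ vanishes outside $\Sigma\cap M$.*

Let $m=su\in M^F$ be a Jordan decomposition. The character formula [DM, 12.5] gives
$$({}^*R_M^Gf)(m)=\bigl({}^*R_{Z_M(s)^0}^{Z_G(s)^0}f_s\bigr)(u),\qquad f_s(x)=f(sx).$$
The right hand side depends only on the values of $f_s$ at unipotent elements. Replacing $G,\Sigma$ by $Z_G(s)^0$ and $s^{-1}\Sigma\cap Z_G(s)^0$, we may assume that $m$ is unipotent and that $f$ is supported on unipotent elements.

By linearity we may then assume that $f$ is the characteristic function of $IC(\bar D,\mathcal X)$. Here $D\subset\Sigma$ is a unipotent class, $\mathcal X$ is an irreducible equivariant local system on $D$, and both are $F$-stable. The generalized Springer correspondence [L84, 6.5] attaches to $(D,\mathcal X)$ a character sheaf $B$ whose restriction to the unipotent variety is a shift of $IC(\bar D,\mathcal X)$. This $B$ is $F$-stable. It is enough to show that $({}^*R_M^G\chi_B)(m)\ne0$ implies $m\in\bar D$.

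Assume that $({}^*R_M^G\chi_B)(m)\ne0$. By 1.1(a) there is an $F$-stable character sheaf $A$ on $M$ with $\chi_A(m)\ne0$ and $\langle R_M^G\chi_A,\chi_B\rangle\ne0$. By 1.1(b), $R_M^G\chi_A$ is a linear combination of the characteristic functions of the $F$-stable summands of $\tilde A$. Hence $B$ is a summand of $\tilde A$.

By 1.1(c) and Frobenius reciprocity [L85, 4.4], we have $\mathrm{Hom}(\mathrm{res}_PB,A)\neq0$. Since $\mathrm{res}_PB$ is a semisimple perverse sheaf [L85, 6.9], $A$ is one of its summands. So the stalk of $\mathrm{res}_PB$ at $m$ is non-zero, and $B|_{mU_P}\ne0$.

All elements of $mU_P$ are unipotent, hence $mU_P$ meets $\bar D$. Conjugation by a suitable cocharacter of $\mathcal Z_M$ contracts $mU_P$ to $m$. Therefore $m\in\bar D$, and (a) is proved.

**1.3.** We show:

(a) *The operator norm of $R_M^G$ is bounded.*

We may assume that $M\ne G$. The Mackey formula ([BM] for $q>2$, [Co] in general) expresses ${}^*R_M^GR_M^G$ as a sum of at most $|W|$ operators
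$$R^M_{M\cap{}^xM}\circ{}^*R^{{}^xM}_{M\cap{}^xM}\circ\mathrm{ad}\,x.$$
So (a) follows by induction on $\dim G$.

**1.4.** Let $g\in G^F$, $D=D_G(g)$ and $f\in cl(M^F)$. We show:

(a) $\displaystyle |R_M^Gf(g)|\le C\,q^{(\dim G-\dim M)/2}\max_{m\in\bar D\cap M^F}\ q^{-(\dim D-\dim D_M(m))/2}\,|f(m)|.$

Let $\gamma\in cl(G^F)$ be equal to $|Z_G(g)^F|$ on the $G^F$-class of $g$ and to $0$ elsewhere. Let $f_0$ be equal to $f$ on $\bar D\cap M^F$ and to $0$ elsewhere. By 1.2(a),
$$R_M^Gf(g)=\langle f,{}^*R_M^G\gamma\rangle=\langle f_0,{}^*R_M^G\gamma\rangle.$$
By 1.3(a) and the Cauchy–Schwarz inequality,
$$|R_M^Gf(g)|^2\le C\,|Z_G(g)^F|\sum_m|f(m)|^2/|Z_M(m)^F|,$$
where $m$ runs over representatives of the $M^F$-classes in $\bar D\cap M^F$.

Each $m_s$ is $G$-conjugate to $g_s$, so it lies in one of at most $|W|$ classes of $M$. The number of unipotent classes in a reductive group of rank $r$ is bounded, and so are the component groups of centralizers. Hence the sum has a bounded number of terms. Moreover, the order of each centralizer is $q$ to the power of its dimension, up to a factor bounded above and below. This gives (a).

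## 2. Dimensions of conjugacy classes

**2.1.** From now on $G$ is as in 0.1. In §2 and §3 the field $\mathbf k$ is arbitrary. We shall use the following result of [L84, 1.2(a)].

(a) *Let $P$ be a parabolic subgroup with Levi subgroup $M$. For $m\in M$ and any conjugacy class $D$ of $G$, we have $\dim(D\cap mU_P)\le\frac12(\dim D-\dim D_M(m))$.*

We call $p$ *special* if $p=2$ and $G$ has type $B,C,F_4$, or if $p=3$ and $G$ has type $G_2$. In this case there is a bijective isogeny from $G$ to the simply connected group of dual type, which interchanges long and short root elements. It preserves Levi subgroups, dimensions of classes and transvections.

Let $h^\vee(G)$ be the dual Coxeter number. For the types $A_r,B_r,C_r,D_r,G_2,F_4,E_6,E_7,E_8$ it equals
$$r+1,\quad 2r-1,\quad r+1,\quad 2r-2,\quad 4,\quad 9,\quad 12,\quad 18,\quad 30.$$
The following facts are well known; see [Sp]. (If all roots have the same length, they are called long.)

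(b) *The long root elements form a class of dimension $2h^\vee(G)-2$. The closure of a unipotent class $\ne\{1\}$ contains a root element. If $p$ is not special, it contains a long root element.*

**2.2.** For a Levi subgroup $M$ and $m\in M$ we set
$$\delta_M(m)=\dim D_G(m)-\dim D_M(m).$$
Let $U,U^-$ be the unipotent radicals of two opposite parabolic subgroups with Levi subgroup $M$. We show:

(a) $\delta_M(m)=2(\dim U-\dim Z_U(m))=2(\dim U^--\dim Z_{U^-}(m))$.

Conjugation by $m$ preserves each factor of the open set $U^-MU$. Hence
$$\dim Z_G(m)=\dim Z_{U^-}(m)+\dim Z_M(m)+\dim Z_U(m).$$
So $\delta_M(m)$ is the sum of the dimensions of the $U$-orbit and the $U^-$-orbit of $m$. By 2.1(a), each of these is at most $\delta_M(m)/2$. This proves (a).

It follows that $\delta_M(m')\le\delta_M(m)$ for every $m'$ in the closure of $D_M(m)$. If $M\ne G$, then $U$ and $U^-$ generate $G$, so $\delta_M(m)=0$ only when $m\in\mathcal Z_G$. Next we show:

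(b) *If $M\ne G$ and $m\notin\mathcal Z_G$, then $\delta_M(m)\ge2d_M$. If equality holds, there is a Levi subgroup $M'\supset M$ with $d_{M'}=1$ and $\delta_{M'}(m)=2$.*

Let $\Lambda$ be the family of non-zero weights, counted with multiplicity, of the torus $\mathcal Z_M^0$ on $\mathrm{Lie}\,G/\mathrm{Lie}\,Z_G(m)$. Thus $|\Lambda|=\delta_M(m)$. Let $\lambda$ be a cocharacter of $\mathcal Z_M^0$, with centralizer $M_\lambda$. By (a) applied to $M_\lambda$, exactly $\delta_{M_\lambda}(m)/2$ members of $\Lambda$ are positive on $\lambda$, and the same number are negative. This number is non-zero when $\lambda\ne0$. Hence $\Lambda$ spans a rational vector space of dimension $d_M$.

Let $\ell$ be a line spanned by a member of $\Lambda$. Choose $\lambda$ vanishing on $\ell$ and on no member of $\Lambda$ outside $\ell$. Choose $\mu$ not vanishing on $\ell$. Comparing $\lambda$ with $a\lambda+\mu$ for $a\gg0$, we see that the two halves of $\ell$ contain equally many members of $\Lambda$. There are at least $d_M$ such lines, so $|\Lambda|\ge2d_M$.

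If equality holds, there are exactly $d_M$ lines, each containing two members. Take $\lambda\ne0$ vanishing on all but one of them, and set $M'=M_\lambda$. Then $\delta_{M'}(m)=2$. The inequality just proved, applied to $M'$, gives $d_{M'}=1$. This proves (b).

**Proposition 2.3.** *Let $g\in G-\mathcal Z_G$ and $D=D_G(g)$. Let $M\ne G$ be a Levi subgroup and let $m\in\bar D\cap M$.*

*(i) We have $\dim D-\dim D_M(m)\ge2d_M$.*

*(ii) If equality holds and $m\in M_{der}$, then $g$ is a transvection.*

Assume first that $m\in\mathcal Z_G$. Then $m^{-1}D$ is a unipotent class $\ne\{1\}$. After applying the isogeny of 2.1 if necessary, we may assume that its closure contains the long root elements. Then
$$\dim D\ge2h^\vee(G)-2\ge2r\ge2d_M.$$
If equality holds throughout, then $M$ is a torus, $G$ has type $A$ or $C$, and $m^{-1}D$ consists of long root elements. If also $m\in M_{der}$, then $m=1$, and $g$ is a transvection.

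Assume now that $m\notin\mathcal Z_G$. Then (i) follows from 2.2(b), since $\dim D\ge\dim D_G(m)$. Suppose that equality holds and that $m\in M_{der}$. Then $m\in D$. Replacing $M$ by the group $M'$ of 2.2(b), we may assume that $d_M=1$ and $\delta_M(m)=2$.

Since $m_s$ lies in the closure of $D_M(m)$, we have $\delta_M(m_s)\le2$. So, relative to a maximal torus of $M$ containing $m_s$, at most one root of $U$ is non-trivial on $m_s$. The product of the roots of $U$ is a character of $M$, hence is trivial on $m_s\in M_{der}$. Therefore no root of $U$ is non-trivial on $m_s$, and $m_s\in\mathcal Z_G$. Thus $m_u\ne1$ and $\delta_M(m_u)=2$.

By 2.1(b), the closure of $D_M(m_u)$ contains a root element $u$ of an almost simple factor $M_1$ of $M$. If $p$ is special we may assume, using the isogeny, that $u$ is long in $G$, hence in $M_1$. If $p$ is not special, we may take $u$ long in $M_1$. In both cases
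$$2\ge\delta_M(u)\ge2\bigl(h^\vee(G)-h^\vee(M_1)\bigr),$$
and the second inequality is strict if $u$ is short in $G$.

The list in 2.1 shows that $h^\vee(M_1)<h^\vee(G)$. Hence $u$ is long in $G$ and $h^\vee(M_1)=h^\vee(G)-1$. By the same list, $M_1\subset G$ is then $SL_r\subset SL_{r+1}$ or $Sp_{2r-2}\subset Sp_{2r}$.

In these two cases $M_{der}=M_1$ meets $\mathcal Z_G$ trivially, so $m=m_u$. The group $U$ has as a quotient the natural representation of $M_1$ or its dual. By 2.2(a), $m-1$ has rank at most one on this quotient. So $m$ is a transvection, and so is $g$. The proposition is proved.

## 3. The fibre over a transvection

**3.1.** Let $g$ be a transvection. We show:

(a) *$\kappa^{-1}(g)$ has pure dimension $\dim G$. It has $n-1$ irreducible components if $G=SL_n$ with $n\geq3$, and is irreducible otherwise.*

By the isogeny of 2.1 it suffices to treat two cases. The first is $G=SL(V)$ with $\dim V=n\ge3$. The second is $G=Sp(V,\omega)$ with $\dim V=n=2r\ge2$.

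Let $\mathcal O$ be the set of $(v,\varphi)\in V\times V^*$ with $v\ne0$, $\varphi\ne0$, and with $\varphi(v)=0$ in the first case, $\varphi=\omega(\cdot,v)$ in the second. Its dimension is $2n-1$, respectively $n$. The transvections are the elements $1+v\otimes\varphi$ with $(v,\varphi)\in\mathcal O$. Set
$$X=\{(x,y,v,\varphi)\in G\times G\times\mathcal O;\ xyx^{-1}=(1+v\otimes\varphi)y\}.$$
The group $G$ acts transitively on $\mathcal O$ with connected stabilizers. Hence the components of $X$ correspond bijectively to those of $\kappa^{-1}(g)$. They have dimension at least $\nu=\dim G+\dim\mathcal O$.

**3.2.** For $y\in G$ let $\mathcal O_y$ be the set of $(v,\varphi)\in\mathcal O$ such that $(1+v\otimes\varphi)y$ is conjugate to $y$. The part of $X$ lying over $D_G(y)$ has dimension $\dim G+\dim\mathcal O_y$.

Let $(v,\varphi)\in\mathcal O_y$, and let $\lambda$ be an eigenvalue of $y$. Let $v_\lambda,\varphi_\lambda$ be the components of $v,\varphi$ along the generalized eigenspace $V_\lambda$. Then:

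(a) $\varphi_\lambda(y^jv_\lambda)=0$ for all $j\ge0$;

(b) $v_\lambda\in(y-\lambda)V_\lambda$, or $\varphi_\lambda$ vanishes on $\ker(y-\lambda)$.

Indeed,
$$\det\bigl((1+v\otimes\varphi)y-t\bigr)=\det(y-t)\bigl(1+\varphi(y(y-t)^{-1}v)\bigr).$$
So equality of the characteristic polynomials means that $\varphi(\mathbf k[y]v)=0$, which is equivalent to (a) for all $\lambda$. If (b) failed, $(1+v\otimes\varphi)y-\lambda$ would have larger rank than $y-\lambda$.

Conditions (a) and (b) define a subset of $V_\lambda\times V_\lambda^*$ of codimension at least $\min(2,\dim V_\lambda)$. If $y$ is scalar on $V_\lambda$, this follows from (b). Otherwise, the equations (a) for $j=0,1$ define an irreducible quadric and a second quadric not containing it.

In the first case, let $e$ be the number of distinct eigenvalues of $y$. In the second case, let $e$ be the number of pairs $\{\lambda,\lambda^{-1}\}$ of eigenvalues with $\lambda\ne\pm1$. In this case $\varphi_\lambda$ is identified with $v_{\lambda^{-1}}$, and (b) imposes a non-trivial condition on $v_\lambda$ for each eigenvalue $\lambda=\pm1$.

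It follows that, unless $y$ has $n$ distinct eigenvalues, $\mathcal O_y$ has codimension $>e$ in $V\times V^*$, respectively in $V$. The characteristic polynomials with given $e$ depend on $e-1$, respectively $e$, parameters. Each belongs to finitely many classes. Hence the part of $X$ where $y$ has a repeated eigenvalue has dimension $<\nu$, and contains no component of $X$.

**3.3.** Let $y$ be diagonal with distinct eigenvalues, in a fixed basis (symplectic in the second case). Then $\mathcal O_y$ is defined by the equations $v_i\varphi_i=0$ for $1\le i\le n$. It is the union of the irreducible sets
$$\mathcal O_I=\{(v,\varphi)\in\mathcal O;\ v_i=0\text{ for }i\notin I,\ \varphi_i=0\text{ for }i\in I\}.$$
In the first case $I$ runs over the non-empty proper subsets of $\{1,\dots,n\}$, and $\dim\mathcal O_I=n$. In the second case $I$ runs over the $2^r$ subsets which index a basis of a Lagrangian subspace, and $\dim\mathcal O_I=r$.

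Let $X_I\subset X$ be defined by the conditions that $y$ is diagonal with distinct eigenvalues and that $(v,\varphi)\in\mathcal O_I$. It is a principal $T$-bundle over an irreducible variety of dimension $r+\dim\mathcal O_I$. Hence $G\cdot X_I$ is irreducible of dimension at most $\dim G+r+\dim\mathcal O_I=\nu$. It depends only on the $W$-orbit of $I$. By 3.2, every component of $X$ is the closure of some $G\cdot X_I$.

In the second case there is one $W$-orbit. In the first case the orbits are indexed by $|I|=1,\dots,n-1$. On the closure of $G\cdot X_I$ we have

(a) $\dim\mathbf k[y]v\le|I|$ and $\dim\varphi\,\mathbf k[y]\le n-|I|$, with equality generically.

So none of these $n-1$ closures contains another. This proves 3.1(a).

**3.4.** Assume that $g\in G^F$. By (a) of 3.3, the Frobenius map of $SL_n(F_q)$ preserves each component of $\kappa^{-1}(g)$. The Frobenius map of $SU_n(F_q)$ interchanges the roles of $V$ and $V^*$, so it maps the component indexed by $i$ to the one indexed by $n-i$. In all cases, the number of $F$-stable components is the number $c(g)$ of 0.2(a). The equations of $\kappa^{-1}(g)$ have bounded degree. So the Lang–Weil estimate gives 0.2(a) for transvections.

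## 4. Proof of 0.1(a),(b) and 0.2(a),(b)

**4.1.** Let $\mathbf k,F$ be as in 0.2. Only finitely many groups are excluded by the assumption on $q$ in 1.1, so we may make that assumption.

Let $G^*$ be the dual group. Let $M$ be an $F$-stable Levi subgroup of $G$, with dual $M^*\subset G^*$. Let $I(M)$ be the union of the rational series $\mathcal E(M^F,s)$ such that $Z_{M^*}(s)$ lies in no proper Levi subgroup of $M^*$. Let $I'(M)\subset I(M)$ be the union of those series for which, in addition, $Z_{G^*}(s)\subset M^*$. We show:

(a) $|I(M)|=O(q^{d_M})$ *and* $|I(M)-I'(M)|=O(q^{d_M-1})$.

Each series has a bounded number of elements. Up to conjugacy, $s$ lies in one of a bounded number of $F$-stable maximal tori $T^*$ of $M^*$. Let $W_s$ be the stabilizer of $s$ in the Weyl group $W_M$ of $M^*$.

The torus $((T^*)^{W_s})^0$ is centralized by $Z_{M^*}(s)$, hence equals $\mathcal Z^0_{M^*}$. It contains $\prod_{w\in W_s}w(s)=s^{|W_s|}$. So $s$ lies in one of a bounded number of cosets of $\mathcal Z^0_{M^*}$. This gives the first estimate.

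If $Z_{G^*}(s)\not\subset M^*$, then $s$ is fixed by some $w\in W-W_M$. Such a $w$ does not fix $\mathcal Z^0_{M^*}$ pointwise. So $s$ lies in a bounded union of cosets of tori of dimension $<d_M$. This gives the second estimate.

**4.2.** Each semisimple $s\in G^{*F}$ determines a smallest Levi subgroup $M^*$ containing $Z_{G^*}(s)$, and this subgroup is $F$-stable. By a theorem of Lusztig (see [CE, 8.27]), $\pm R_M^G$ is then a bijection $\mathcal E(M^F,s)\to\mathcal E(G^F,s)$. The group $N_{G^{*F}}(M^*)/M^{*F}$, of order $n_M$ say, acts freely on the $M^{*F}$-classes of such $s$. Therefore

(a) $\displaystyle\sum_{\chi\in\mathrm{Irr}\,G^F}\frac{\chi(g)}{\chi(1)}=\sum_M\frac1{n_M}\sum_{\psi\in I'(M)}\frac{R_M^G\psi(g)}{R_M^G\psi(1)}.$

Here $M$ runs over the $F$-stable Levi subgroups up to $G^F$-conjugacy; their number is bounded. We have $R_M^G\psi(1)=a_M\psi(1)$, where $a_M=\pm|G^F|_{p'}/|M^F|_{p'}$ is independent of $\psi$. Note that $|a_M|^{-1}=O(q^{-(\dim G-\dim M)/2})$.

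Let $g\in G^F$ be non-central, and let $M\ne G$. By 1.4(a) and 2.3(i), any $f\in cl(M^F)$ satisfies

(b) $|a_M^{-1}R_M^Gf(g)|\le Cq^{-d_M}\max|f|$.

If $g$ is not a transvection and $f$ vanishes outside $M_{der}$, then 2.3(ii) gives

(c) $|a_M^{-1}R_M^Gf(g)|\le Cq^{-d_M-1/2}\max|f|$.

Applying (b) to $f=\psi/\psi(1)$ and using 4.1(a), we obtain

(d) $\sum_\chi|\chi(g)|/\chi(1)=O(1)$ *for every non-central $g\in G^F$.*

**4.3.** Assume now that $g$ is neither central nor a transvection. We evaluate 4.2(a).

Gluck's theorem [Gl] states that

(a) $|\chi(g)|/\chi(1)=O(q^{-1/2})$ *for every irreducible $\chi\ne1$ and every non-central $g$.*

Since $|I(G)|$ is bounded, the term $M=G$ is $1+O(q^{-1/2})$.

For $M\ne G$ set
$$f=\sum_{\psi\in I(M)}\psi/\psi(1),\qquad f'=\sum_{\psi\in I(M)-I'(M)}\psi/\psi(1).$$
The term indexed by $M$ is $n_M^{-1}a_M^{-1}R_M^G(f-f')(g)$.

Multiplication by a character of $(M/M_{der})^F$ translates the parameter $s$ by a central element of $M^*$ [CE, 8.26]. So it permutes $I(M)$ and fixes $f$. Hence $f$ vanishes outside $M_{der}$. By 4.1(a) and 4.2(c), $f$ contributes $O(q^{-1/2})$. By 4.1(a) and 4.2(b), $f'$ contributes $O(q^{-1})$.

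Thus the sum 4.2(a) is $1+O(q^{-1/2})$. Together with 0.3(a) and 3.4, this proves 0.2(a).

**4.4.** Let $\mathbf k$ be an algebraic closure of a finite field, and let $g$ be neither central nor a transvection. Choose $F$ fixing $g$ and each component of $\kappa^{-1}(g)$. Apply 0.2(a) to the powers of $F$. The Lang–Weil estimate shows that $\kappa^{-1}(g)$ has dimension $\dim G$, with exactly one component of that dimension. There are no smaller components, so $\kappa^{-1}(g)$ is irreducible.

To pass to an arbitrary $\mathbf k$, consider the Chevalley scheme over $\mathbf Z$ defined by $G$. The points over which the geometric fibre of $\kappa$ is irreducible of dimension $\dim G$ form a constructible set [EGA, 9.2.6, 9.7.7]. So do the points which are neither central nor transvections. The first set contains every closed point of the second. A non-empty constructible subset of a scheme of finite type over $\mathbf Z$ contains a closed point. Hence the first set contains the second.

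Together with 3.1(a), this proves 0.1(b). It also shows that all fibres over $G-\mathcal Z_G$ have dimension $\dim G$. Since $G\times G$ and $G$ are smooth, 0.1(a) follows.

**4.5.** We prove 0.2(b). Let $S=G^F/\mathcal Z_G^F$, and let $h\ne1$ be the image of $g$. The number of ways of writing $h$ as a commutator is
$$|\mathcal Z_G^F|^{-2}\sum_{z\in\mathcal Z_G^F}N(gz).$$
At most one of the elements $gz$ is a transvection. So the assertion follows from 0.2(a).

It remains to treat the Suzuki and Ree groups, of type $B_2,G_2,F_4$, where $q^2$ is an odd power of $p$. The statements 4.1(a), 4.2(a) and 4.3(a) hold for them as well (for the bijection in 4.2 see [GM, 3.3.22]). We have $\sum_\chi|\chi(g)|^2=O(q^{\dim Z_G(g)})$. So, by the Cauchy–Schwarz inequality, the term indexed by $M\ne G$ in 4.2(a) is
$$O\bigl(q^{(\dim M+d_M-\dim D_G(g))/2}\bigr).$$
In the three types, $F$-stability gives $\dim M+d_M\le4,4,14$ and $\dim D_G(g)\ge6,6,16$ respectively. (The two classes of dimension $4$ in type $B_2$ are interchanged by $F$.) So these terms tend to $0$, and 0.2(b) is proved.

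## 5. Generating pairs

**5.1.** In 5.1–5.4 we assume that $\mathbf k$ is uncountable. Let $\pi:G\to T/W$ be the adjoint quotient. Each fibre of $\pi$ is a finite union of classes. We show:

(a) *If $z\in\mathcal Z_G$, then $\dim\kappa^{-1}(z)\le\dim G+r$. The inequality is strict if $z\ne1$.*

The pairs $(x,y)\in\kappa^{-1}(z)$ with $y$ in a given class form a set of dimension at most $\dim G$. For such a pair, $\pi(y)$ is fixed by translation by $z$. If $z\ne1$, this translation moves $\pi(1)$, so its fixed set has dimension $<r$. This proves (a).

**5.2.** Let $g$ be neither central nor a transvection. Set $D=D_G(g)$ and $X=\kappa^{-1}(D)$. By 0.1(a),(b), $X$ is irreducible of dimension $\dim G+\dim D$. We show:

(a) *The maps $X\to T/W$ given by $(x,y)\mapsto\pi(y)$ and $(x,y)\mapsto\pi(x)$ are dominant.*

Let $U,U^-$ be the unipotent radicals of two opposite Borel subgroups containing $T$. By [CEG], every non-central class meets $U^-U$. Choose $u^-u\in D$ with $u^-\in U^-$, $u\in U$, and let $t\in T$ be regular. In the product $u^-u=(u^-t)(t^{-1}u)$, the factors are conjugate to $t$ and $t^{-1}$. So $u^-u=\kappa(x,y)$ with $y$ conjugate to $t$. This proves the first assertion. The second follows, since $\kappa(xyx^{-1},x^{-1})=\kappa(x,y)$.

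**5.3.** Let $H\neq G$ be a subgroup containing $T$ which is either parabolic or connected semisimple. Let $X_H$ be the set of $(x,y)\in X\cap(H\times H)$ such that $y$ is regular semisimple in $G$. We show:

(a) $\dim X_H<\dim H+\dim D$.

Assume first that $H$ is semisimple. Then $D\cap H$ is a finite union of $H$-classes. Let $D_H(c)$ be one of them. Let $S$ be a maximal torus of the product of those almost simple factors of $H$ which commute with $c$, and let $e=\dim S$.

Apply 0.1(a) and 5.1(a) to the factors of the simply connected cover of $H$. We find that the pairs in $H\times H$ with commutator in $D_H(c)$ form a set of dimension at most $\dim H+\dim D_H(c)+e$.

If $e=0$, we have $\dim D_H(c)<\dim D$, because $D$ generates $G$. If $e>0$, then $D_H(c)$ lies in the proper Levi subgroup $L=Z_G(S)$, and $d_L\ge e$. So $\dim D_H(c)\le\dim D-2e$ by 2.3(i). In both cases (a) follows.

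Assume now that $H=P$ is parabolic, with Levi subgroup $M$. Let $(\bar x,\bar y)\in M\times M$ be the image of $(x,y)\in X_P$. The element $c=\kappa(\bar x,\bar y)$ lies in $\bar D\cap M_{der}$, which is a finite union of $M$-classes. Fix one such class $D_M(c)$, and set
$$b=\tfrac12(\dim D-\dim D_M(c)).$$

For fixed $y$, the map $x\mapsto\kappa(x,y)$ is injective on $\bar xU_P$, since $Z_{U_P}(y)=1$. By 2.1(a), the fibre of $X_P$ over $(\bar x,\bar y)$ therefore has dimension at most $\dim U_P+b$.

The group $M_{der}$ is a direct product of simply connected almost simple groups $K_i$. Write $c=(c_i)$ accordingly. Let $L\subset M$ be a Levi subgroup such that $L_{der}$ is the product of those $K_i$ in which $c_i$ is not central. Then $c\in L$ and $D_L(c)=D_M(c)$.

Write the dimension of $\kappa^{-1}(c)\cap(M\times M)$ as $\dim M+e$. By 0.1(a) and 5.1(a) we have $e\le d_L$, with strict inequality unless $c\in L_{der}$. By 2.3 we have $d_L\le b$, with strict inequality if $c\in L_{der}$. Hence $e<b$. So the part of $X_P$ attached to $D_M(c)$ has dimension at most
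$$\dim M+e+\dim D_M(c)+\dim U_P+b<\dim P+\dim D.$$
This proves (a).

**5.4.** We prove 0.1(c). By 5.2(a), for $(x,y)$ outside a countable union of proper closed $G$-stable subsets of $X$, each of $x,y$ is regular and generates a dense subgroup of a maximal torus. The closure of $\langle x,y\rangle$ is then connected and of maximal rank.

If this closure is not $G$, it is semisimple or lies in a proper parabolic subgroup. Then $(x,y)\in G\cdot X_H$ for one of the finitely many $H$ of 5.3. By 5.3(a), $\dim G\cdot X_H<\dim X$. Hence:

(a) *Outside a countable union of proper closed subsets of $\kappa^{-1}(g)$, the pair $(x,y)$ generates a dense subgroup of $G$.*

Since $\mathbf k$ is uncountable, such pairs are dense in $\kappa^{-1}(g)$.

Put $a=xyx^{-1}$ and $a'=ax^{-1}a^{-1}$, so that $\langle a,a'\rangle=\langle x,y\rangle$. After right translation, the image of $d\kappa$ at $(x,y)$ is
$$(1-\mathrm{Ad}\,a)\mathfrak g+(1-\mathrm{Ad}\,a')\mathfrak g,\qquad\mathfrak g=\mathrm{Lie}\,G.$$
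For a pair as in (a), the cokernel is thus the space of $G$-coinvariants of $\mathfrak g$. Every root vector and every coroot has image $0$ in this space. These elements span $\mathfrak g$, since $G$ is simply connected. So $\kappa$ is smooth at $(x,y)$.

The scheme $\kappa^{-1}(g)$ is an irreducible local complete intersection with a smooth point, hence is reduced. For an arbitrary $\mathbf k$, reducedness follows by extension of scalars. This proves 0.1(c).

**5.5.** We prove 0.2(c). Let $G_{ad}$ be the adjoint group and $T_{ad}$ the image of $T$. We use the following result of Larsen and Pink [LP, Theorem 0.5].

(a) *There is a representation $V$ of the split adjoint group over $\mathbf Z$ with the following property. If a finite subgroup $\Gamma\subset G_{ad}$ has the same invariant subspaces in $V_{\mathbf k}$ as $G_{ad}$, then $(G_{ad}^{F_0})_{der}\subset\Gamma\subset G_{ad}^{F_0}$ for an endomorphism $F_0$, some power of which is a Frobenius map.*

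Let $\Omega\subset G\times G$ be the set of pairs having the same invariant subspaces in $V_{\mathbf k}$ as $G$. It is constructible and defined over $\mathbf Z$. By 5.4(a), applied over an uncountable extension of $\mathbf k$, the set $\kappa^{-1}(g)-\Omega$ has dimension $<\dim G$.

By 5.2(a), the map $\pi':\kappa^{-1}(g)\to T_{ad}/W$ defined by the class of $y_s$ is dominant. So the union of its fibres of dimension $>\dim G-r$ also has dimension $<\dim G$.

These two sets belong to constructible families over $\mathbf Z$. Hence they contain $O(q^{\dim G-1})$ points fixed by $F$, and we may discard them.

For a remaining pair $(x,y)\in\kappa^{-1}(g)^F$, apply (a) to the image of $\langle x,y\rangle$ in $G_{ad}$. Let $F_1$ be the standard $p$-th power Frobenius map or, in types $B_2,G_2,F_4$ with $p$ special, the isogeny whose square is that map. On $T_{ad}/W$, the maps $F,F_0$ act as $\phi F_1^a$ and $\phi_0F_1^b$. Here $a,b\geq1$, and $\phi,\phi_0$ are diagram automorphisms, which commute with $F_1$.

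If $b\ge a$, then $\langle x,y\rangle$ has bounded index in $G^F$. For large $q$ the group $G^F$ is quasi-simple and has no proper subgroup of bounded index. So $\langle x,y\rangle=G^F$.

If $b<a$, then $\pi'(x,y)$ is fixed by both $F$ and $F_0$. It is therefore fixed by $\phi'F_1^c$, where $c=\gcd(a,b)\le a/2$ and $\phi'$ is a diagram automorphism. This map has $O(q^{rc/a})$ fixed points on $T_{ad}/W$. Summing over $c\le a/2$ and over $\phi'$, we find $O(q^{r/2})$ possibilities for $\pi'(x,y)$. So there are $O(q^{\dim G-r/2})$ pairs of this kind.

Comparing with 0.2(a), we obtain 0.2(c).

## 6. Complements

**6.1.** In this section $\mathbf k$ is as in 0.2. Let $D_1,\dots,D_j$ be non-central conjugacy classes, with $j\ge2$. We show:

(a) *The variety $\{(x,y,g_1,\dots,g_j)\in G^2\times\prod_iD_i;\ \kappa(x,y)=g_1\cdots g_j\}$ is irreducible of dimension $\dim G+\sum_i\dim D_i$.*

We may assume that each $D_i$ is $F$-stable. Write $\chi[D]$ for the average of $\chi$ over $D^F$. The number of rational points of the variety is
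$$|G^F|\prod_i|D_i^F|\ \sum_\chi\prod_i\frac{\chi[D_i]}{\chi(1)}.$$
By 4.2(d) and 4.3(a), the sum is $1+O(q^{-1/2})$. We conclude as in 4.4.

**6.2.** Let $D_1,D_2$ be regular conjugacy classes, not necessarily semisimple. We show:

(a) *The multiplication map $D_1\times D_2\to G$ is flat over $G-\mathcal Z_G$.*

We may assume that $D_1,D_2$ are $F$-stable. By [L20, 3.6(c)], the characteristic function of $D_i^F$ is a linear combination of Deligne–Lusztig characters. Hence $\chi[D_i]$ does not change when $\chi$ is replaced by its orthogonal projection on the span of these characters.

That projection is a combination of at most $|W|$ Deligne–Lusztig characters, with coefficients of absolute value at most $1$. Their values at regular elements are bounded, by the character formula and [DL, 9.16]. So $\chi[D_i]=O(1)$.

By 4.2(d), the number of rational points in the fibre over a non-central $g\in G^F$ is
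$$\frac{|D_1^F||D_2^F|}{|G^F|}\sum_\chi\frac{\chi[D_1]\,\chi[D_2]\,\chi(g^{-1})}{\chi(1)}=O(q^{\dim G-2r}).$$
Hence this fibre has dimension at most $\dim(D_1\times D_2)-\dim G$. Since $D_1\times D_2$ and $G$ are smooth, (a) follows.
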